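# Fourth moments of eigenforms and the sup-norm problem on arithmetic hyperbolic 3-manifolds

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that an $L^2$-normalized Hecke–Maass form of eigenvalue $\lambda$ on a congruence arithmetic hyperbolic 3-manifold, compact or not, is $O(\lambda^{3/8+\varepsilon})$. This improves the exponent $5/12$ of Blomer, Harcos and Milićević. We also bound the pointwise fourth moment over a spectral window of bounded length at height $T$ by $T^{3+\varepsilon}$, which is optimal in general. The proof continues a theta kernel holomorphically in the Weil variable and combines energy estimates for the Klein–Gordon equation with a weighted inequality for heights of lattices.

## 1. Introduction

A Laplace eigenfunction $\varphi$ of eigenvalue $\lambda$ on a compact Riemannian $n$-manifold satisfies the local bound $\|\varphi\|_\infty\ll\lambda^{(n-1)/4}\|\varphi\|_2$. The sup-norm problem asks how far this exponent can be lowered for Hecke eigenforms on arithmetic manifolds. For surfaces, Iwaniec and Sarnak [IS] used amplification to replace $1/4$ by $5/24+\varepsilon$.

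In dimension three the local exponent is $1/2$, and eigenforms can be large. Rudnick and Sarnak [RS] and Milićević [Mi] found manifolds on which they reach $\lambda^{1/4-\varepsilon}$. In the other direction, following work of Koyama, Blomer, Harcos and Milićević [BHM] proved
$$\|\varphi\|_\infty\ll_\varepsilon\lambda^{5/12+\varepsilon}\|\varphi\|_2$$
for newforms of square-free level over $\mathbb Q(i)$. Other fields and levels are treated in [BHMM] and [As]. Like the Iwaniec–Sarnak exponent, $5/12$ is five sixths of the local one, and it is described in [BHM] as the likely limit of the available methods. To our knowledge it has not been improved for any arithmetic 3-manifold. We improve it for all congruence ones.

Let $F$ be a number field with exactly one complex place $w$, and let $B$ be a quaternion algebra over $F$ that is ramified at every real place. For a compact open subgroup $U\subset B^\times(\mathbb A_f)$, put
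$$M=B^\times(F)\backslash B^\times(\mathbb A)/UK_\infty,\qquad K_\infty=\mathbb C^\times\mathrm{SU}(2)\times\prod_{v\text{ real}}B_v^\times .$$
This is a finite union of congruence quotients of $\mathbb H^3$, which we equip with the probability measure. It is compact unless $F$ is imaginary quadratic and $B=M_2(F)$. A *Hecke–Maass form* is a function on $M$ lying in an infinite-dimensional cuspidal automorphic representation of $B^\times(\mathbb A)$. We write its Laplace eigenvalue as $\lambda=1+t^2$.

**Theorem 1.1.** *Let $\{\varphi_j\}$ be an orthonormal system of Hecke–Maass forms on $M$, and let $\Omega\subset M$ be compact. For $z\in\Omega$ and $T\ge2$,*
$$\sum_{|t_j-T|\le1}|\varphi_j(z)|^4\ll_{M,\Omega,\varepsilon}T^{3+\varepsilon}.$$

**Theorem 1.2.** *Every Hecke–Maass form $\varphi$ on $M$ satisfies*
$$\sup_{z\in M}|\varphi(z)|\ll_{M,\varepsilon}\lambda^{3/8+\varepsilon}\|\varphi\|_2 .$$

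Both theorems are unconditional. Unlike [BHM] and [BHMM], we do not track the dependence on the level.

The local Weyl law bounds the sum in Theorem 1.1 by $T^4$, and [BHM] lowers this to $T^{11/3+\varepsilon}$ where it applies. The exponent $3$ cannot be reduced in general. Indeed, in the example of [RS], a fixed linear combination of point values vanishes on all but $O(T^2)$ forms with $t_j\le T$, while the sum of its squares is $\gg T^3$. By Cauchy–Schwarz, the fourth moment over $t_j\le T$ is $\gg T^4$ at one of these points. Theorem 1.2 closes half of the gap between the local exponent $1/2$ and the lower bound $1/4$.

The use of theta kernels to bound fourth moments is due to Steiner [St1], Khayutin–Steiner [KS] and Khayutin–Nelson–Steiner [KNS]; see also Nelson [Ne]. These papers concern the sphere $S^3$ and the weight and level aspects on surfaces. In the eigenvalue aspect on hyperbolic surfaces, Steiner [St2] reduced a sharp fourth moment bound to a counting problem, and Assing and Humphries [AH] proved one for dyadic windows at Heegner points.

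Two further ideas come from elsewhere. Holomorphic continuation as a way of removing exponentially small factors goes back to Sarnak [Sa] and Bernstein–Reznikov [BR]. Our treatment of heights of lattices adapts the system of inequalities of Eskin, Margulis and Mozes [EMM], which was applied to theta sums in [BGHM].

Section 2 outlines the argument. Sections 3 and 4 construct the theta kernel and continue it. Sections 5 and 6 contain the energy estimates and the inequality for heights. Section 7 bounds the kernel by a height, and Section 8 proves the theorems.

## 2. General Method

Suppose for the moment that $M=\mathrm{SL}_2(\mathbb Z[i])\backslash\mathbb H^3$. Shimizu's theta kernel at $(z,z)$ is a function $\Theta$ of a third point $(\alpha,y)\in\mathbb H^3$. Up to factors $t_j^{\pm\varepsilon}$, its cuspidal part is
$$\sum_j t_j^{1/2}e^{-\pi t_j/2}\,|\varphi_j(z)|^2\,\varphi_j(\alpha,y).$$
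Continuing $y$ to $1/T-i\xi$ cancels the exponential factor for $t_j\asymp T$. At the same time, $\Theta$ becomes a quadratic exponential sum in eight variables of length $T^{1/2}$, depending on $X=(\alpha,\xi)\in\mathbb R^3$. Square-root cancellation would mean $\Theta\ll T^2$, and would give the bound $T^3$ for the fourth moment.

This estimate for $\Theta$ fails in general, even in mean square. Otherwise Bessel's inequality would give the bound $T^{3+\varepsilon}$ for the whole range $t_j\asymp T$, contrary to the example above. We therefore pair $\Theta$ with a combination $u$ of forms from a single window, and show that $u$ cannot concentrate where $\Theta$ is large.

As a function of $X$, the form $u$ solves a Klein–Gordon equation. Consequently a cube of side $\rho$ carries at most a fraction $O(\rho)$ of its energy. The kernel, in turn, is bounded by $T^2$ times the square root of the height of a lattice that moves with $X$. Proposition 6.1 shows that this limit on concentration compensates for the growth of the height, whatever the initial lattice. No Diophantine analysis of $z$ is needed.

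Throughout, $T$ is large, $e(x)=e^{2\pi ix}$, and implied constants may depend on $M$, $\Omega$ and $\varepsilon$. The value of $\varepsilon$ may change from line to line. We give $[G]=G(F)\backslash G(\mathbb A)$ its probability measure.

## 3. The Theta Kernel

### 3.1. Notation

Write $n(b)=\left(\begin{smallmatrix}1&b\\0&1\end{smallmatrix}\right)$ and $a(y)=\mathrm{diag}(y^{1/2},y^{-1/2})$. Let $\nu$ be the reduced norm and $B^1$ its kernel. Let $\psi$ be the standard character of $\mathbb A/F$, so that $\psi_w(x)=e(2\operatorname{Re}x)$.

By reduction theory, every $z\in M$ is represented by $gg_f$, where $g_f$ lies in a fixed finite subset of $B^\times(\mathbb A_f)$ and
$$g=n(x_0)a(y_0)\in\mathrm{SL}_2(\mathbb C)\subset B_w^\times,\qquad x_0\ll1,\quad y_0\gg1 .$$
For $z\in\Omega$ we also have $y_0\ll1$. Translating the forms by $g_f$ and conjugating $U$, we may assume that $g_f=1$.

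We may also shrink $U$. Thus we assume that $U=\prod U_v$, and that the following holds for a sufficiently large non-empty finite set $S$ of finite places. For finite $v\notin S$, we have $U_v=\mathrm{GL}_2(\mathcal O_v)$ and $\psi_v$ is unramified. For $v\in S$,
$$U_v=(U_v\cap F_v^\times)(U_v\cap B_v^1).\tag{3.1}$$

Let $\omega$ be the Weil representation of $\mathrm{SL}_2(\mathbb A)$ on the Schwartz space of $B(\mathbb A)$ [JL, §1]. It satisfies
$$\omega\big(n(b)\,\mathrm{diag}(a,a^{-1})\big)\Phi(x)=|a|_{\mathbb A}^2\,\psi(b\nu(x))\,\Phi(ax).$$
Define $\Phi=\bigotimes\Phi_v$ as follows. At $w$, take $\Phi_w(x)=\exp(-2\pi\|x\|^2)$ with the Frobenius norm; this function is fixed by $\omega(\mathrm{SU}(2))$. At real places, take $\exp(-2\pi\nu(x))$. For $v\in S$ take $\mathbf 1_{U_v}$, and elsewhere take $\mathbf 1_{M_2(\mathcal O_v)}$.

For a Schwartz function $\Psi$ on $B_w$ and $g_1,g_2\in B^1(\mathbb A)$, set
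$$\Theta_\Psi(g_1,g_2;h)=\sum_{\gamma\in B}\omega(h)\Big(\Psi\otimes\bigotimes_{v\ne w}\Phi_v\Big)(g_1^{-1}\gamma g_2).$$

### 3.2. The Theta Lift

Let $\Pi$ be a representation containing a Hecke–Maass form on $M$ with $|t-T|\le1$, and let $\Pi'$ be its Jacquet–Langlands transfer to $\mathrm{GL}_2$. Let $f=f_\Pi\in\Pi'$ be the cusp form with the following components in the Kirillov model:
$$W_w(y)=|y|K_{it}(4\pi|y|),\qquad W_v(y)=ye^{-2\pi y}\mathbf 1_{y>0}\ \ (v\text{ real}),\qquad W_v=\mathbf 1_{\nu(U_v)}\ \ (v\in S).$$
At all other places $W_v$ is spherical, with $W_v(1)=1$. The conductor of $\Pi'$ is bounded in terms of $U$. By the local functional equation, $f$ is therefore fixed by an open subgroup of $\mathrm{GL}_2(\mathbb A_f)$ depending only on $U$. Put
$$N=N_\Pi=\|f\|_{L^2([\mathrm{SL}_2])},\qquad A_\Pi=\sum_{\varphi_j\in\Pi}|\varphi_j(z)|^2 .$$

We use Shimizu's theorem [Sh] in the following form; see [Wa] or [HK, §5] for arbitrary number fields. The function
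$$\mathcal K(g_1,g_2)=\int_{[\mathrm{SL}_2]}\Theta_{\Phi_w}(g_1,g_2;h)\overline{f(h)}\,dh$$
is a finite sum of products $\varphi(g_1)\overline{\varphi'(g_2)}$ with $\varphi,\varphi'\in\Pi$.

**Lemma 3.1.** *The number $\mathcal K(g,g)$ is real, and $\mathcal K(g,g)\gg N^2A_\Pi$.*

*Proof.* Let $\varphi\in\Pi$ be a function on $M$. We claim that
$$\int_{[B^1]}\Theta_{\Phi_w}(g_1,g_2;h)\varphi(g_2)\,dg_2=c\,\varphi(g_1)f(h),\tag{3.2}$$
with $c>0$ independent of $\Pi$. By weak approximation it suffices to take $h=n(b)\,\mathrm{diag}(a,a^{-1})$.

Elements of norm zero do not contribute, since $S\neq\emptyset$. Elements of norm $\beta\in F^\times$ exist exactly when $\beta$ is positive at the real places, and they then form one $B^1(F)$-orbit. If $\chi_\Pi$ is the central character, the left side of (3.2) unfolds to
$$\chi_\Pi(a)^{-1}\sum_{\beta\in F^\times}\psi(\beta b)\,|a^2\beta|_{\mathbb A}\int_{\nu(x)=a^2\beta}\Phi(x)\varphi(g_1x)\,dx .$$
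Up to the normalization of measures, the local operator $|y|_v\int_{\nu(x)=y}\Phi_v(x)\Pi(x)\,dx$ multiplies $\varphi$ by $W_v(y)$. This is clear at real places and for $v\in S$. At the other finite places it is the formula for the spherical Whittaker function in terms of Hecke eigenvalues. At $w$ it holds because the Selberg transform of $\exp(-r\cosh d)$ on $\mathbb H^3$ is $4\pi K_{it}(r)/r$. We obtain the Fourier expansion of $f$, which proves (3.2).

The kernel $\mathcal K$ is invariant in each variable under $(UK_\infty)\cap B^1(\mathbb A)$. A vector of $\Pi$ fixed by this group is fixed by $UK_\infty$. At infinity and in $S$ this follows from the central character and (3.1). Elsewhere it follows from the Iwasawa decomposition.

Hence $\mathcal K\in\mathcal V\otimes\overline{\mathcal V}$, where $\mathcal V$ consists of the restrictions to $[B^1]$ of the functions on $M$ that lie in $\Pi$. By (3.2), $\mathcal K$ is $cN^2$ times the reproducing kernel of $\mathcal V$. Therefore
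$$cN^2|\varphi(z)|^2\le\mathcal K(g,g)\|\varphi\|^2_{L^2([B^1])}\ll\mathcal K(g,g)\|\varphi\|^2_{L^2(M)} .$$
Now take $\varphi=\sum_{\varphi_j\in\Pi}\overline{\varphi_j(z)}\varphi_j$. ∎

### 3.3. The Norm of the Lift

For factorizable $f_1,f_2\in\Pi'$ that are normalized and spherical at the finite places outside $S$, the Rankin–Selberg method gives
$$\langle f_1,f_2\rangle_{[\mathrm{PGL}_2]}=c_{F,S}\,L^S(1,\Pi',\mathrm{Ad})\prod_{v\in S\text{ or }v\mid\infty}\int_{F_v^\times}W_{1,v}\overline{W_{2,v}}\,d^\times y .\tag{3.3}$$
We also use the standard bounds
$$L^S(1,\Pi',\mathrm{Ad})\gg T^{-\varepsilon},\qquad L^S(1+\varepsilon,\Pi'\times\widetilde{\Pi'})\ll T^\varepsilon .\tag{3.4}$$
For these facts see [HL], [Li] and [MV, §2.2]. Finally, the identity $\int_0^\infty K_{it}(y)^2y\,dy=\pi t/(2\sinh\pi t)$ gives $\|W_w\|^2\asymp Te^{-\pi t}$.

**Lemma 3.2.** *We have $N^2\gg T^{1-\varepsilon}e^{-\pi t}$. If $\Pi_1$ and $\Pi_2$ are not twists of each other, then $\Pi_1'$ and $\Pi_2'$ have orthogonal restrictions to $[\mathrm{SL}_2]$.*

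*Proof.* Fourier inversion in the determinant gives
$$\langle f_1,f_2\rangle_{[\mathrm{SL}_2]}=\sum_\chi\langle f_1\otimes\chi,f_2\rangle_{[\mathrm{PGL}_2]},$$
where $\chi$ runs over the Hecke characters for which the central characters agree. This proves the second claim.

Take $f_1=f_2=f$. A term vanishes unless $\chi$ is unramified at the finite places outside $S$ and $\Pi'\otimes\chi=\Pi'$. In that case $f\otimes\chi\in\Pi'$ has components $\chi_vW_v$. Each integral $\int\chi_v|W_v|^2$ in (3.3) is non-negative, by the choice of $W_v$. We may thus keep only $\chi=1$ and apply (3.4). ∎

## 4. Holomorphic Continuation

Realize $\Pi'_w$ on $L^2(\mathbb C)$, so that its unit spherical vector $p_\circ$ has the translates
$$\big(n(\alpha)a(y)p_\circ\big)(b)=\pi^{-1/2}\big(y+|b-\alpha|^2/y\big)^{-1-it}.$$
For a smooth vector $p$, let $f[p]$ be the cusp form obtained from $f$ by replacing $p_\circ$ with $p$. Since $\Pi'_w$ is irreducible under $\mathrm{SL}_2(\mathbb C)$, the norm of $f[p]$ on $[\mathrm{SL}_2]$ is $N\|p\|$. We also have
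$$\omega\big(n(\alpha)a(y)\big)\Phi_w(x)=y^2e\big(2\operatorname{Re}(\alpha\det x)\big)\exp(-2\pi y\|x\|^2).$$
Both expressions are holomorphic in $\operatorname{Re}y>0$, with values in the smooth vectors and the Schwartz functions respectively.

For $X=(\alpha,\xi)\in\mathbb C\times\mathbb R=\mathbb R^3$, put $\zeta=\xi+i/T$. Let $p_X$ and $\Phi_X$ be the values of these expressions at $y=-i\zeta$, and write $\Theta_X(h)=\Theta_{\Phi_X}(g,g;h)$.

All cubes in $\mathbb R^3$ are axis-parallel. A cube $I$ has centre $X_I$, side $\ell(I)$ and volume $|I|$, and $cI$ denotes its concentric dilate. Let $I_0$ be the cube of side $1/8$ centred at $(\alpha,\xi)=(0,1)$.

**Lemma 4.1.** *For $X\in4I_0$ we have $\|p_X\|\asymp e^{\pi t/2}$. Any derivative of $p_X$ of total order $k$, in $X$ and along the Lie algebra, has norm $\ll_kT^ke^{\pi t/2}$.*

*Proof.* Put $r=|b-\alpha|$ and $q=y+r^2/y$, with $y=1/T-i\xi$. Then
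$$\operatorname{Re}q\asymp(1+r^2)/T,\qquad\operatorname{Im}q=\xi\big(r^2/|\zeta|^2-1\big),\qquad R:=(1+r^2)/|q|\gg1 .$$
Since $\arg q\le\pi/2-\operatorname{Re}q/|q|$, there is a constant $c>0$ with
$$|q^{-1-it}|=|q|^{-1}e^{t\arg q}\le e^{\pi t/2}(1+r^2)^{-1}Re^{-cR}.$$
Each derivative in $X$ costs a factor $O(TR)$, and the powers of $R$ are absorbed by $e^{-cR}$. The Lie algebra acts on the translates of $p_\circ$ through Killing fields of $\mathbb H^3$. These have polynomial coefficients in $(\alpha,\bar\alpha,y)$, and the resulting identities persist for complex $y$. This gives all the upper bounds. For $3\le r\le4$ we have $\arg q=\pi/2-O(1/T)$, which gives the lower bound. ∎

Let $\mathcal P$ be a set of representations $\Pi$ as in §3.2, no two of which are twists of each other. Given $c_\Pi\ge0$ with $\sum c_\Pi^2=1$, define
$$u(h,X)=\sum_{\Pi\in\mathcal P}c_\Pi N_\Pi^{-1}e^{-\pi t_\Pi/2}f_\Pi[p_X](h).$$

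**Proposition 4.2.** *We have*
$$\sum_{\Pi\in\mathcal P}c_\Pi A_\Pi\ll T^{-1/2+\varepsilon}\int_{[\mathrm{SL}_2]}\int_{I_0}|\Theta_X(h)|\,|u(h,X)|\,dX\,dh .$$

*Proof.* The pairing $(\Psi,p)\mapsto\int\Theta_\Psi(g,g;h)\overline{f[p](h)}\,dh$ is continuous, because theta functions have moderate growth and cusp forms decay rapidly. It is invariant under $\mathrm{SL}_2(\mathbb C)$. As $\Phi_w$ is fixed by $\mathrm{SU}(2)$, its value at $(\Phi_w,p)$ is $\mathcal K(g,g)\langle p_\circ,p\rangle$.

Translating by $n(\alpha)a(y)$ and continuing in $y$, we find that its value at $(\Phi_X,p)$ is $\mathcal K(g,g)\langle p_X,p\rangle$. Take $p=p_X$. By Lemmata 3.1, 3.2 and 4.1,
$$\int_{[\mathrm{SL}_2]}\Theta_X(h)\overline{u(h,X)}\,dh\gg\sum_\Pi c_\Pi A_\Pi N_\Pi e^{\pi t_\Pi/2}\gg T^{1/2-\varepsilon}\sum_\Pi c_\Pi A_\Pi .$$
Integrate over $X\in I_0$. ∎

The forms in $u$ have slightly different eigenvalues. To obtain a closed system of equations, put $\theta_\Pi=(1+t_\Pi^2-T^2)/(3T)\in[-1,1]$. Define $u_k$ like $u$, with $c_\Pi\theta_\Pi^k$ in place of $c_\Pi$, and let $\mathbf u=(2^{-k}u_k)_{k\ge0}$, a function with values in $\ell^2$. The eigenvalue equation on $\mathbb H^3$, continued to $y=-i\zeta$, reads
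$$\partial_\xi^2u_k-\Delta_\alpha u_k-\zeta^{-1}\partial_\xi u_k+\zeta^{-2}(T^2u_k+3Tu_{k+1})=0 .\tag{4.1}$$
Hence, on $4I_0$ and for every $h$,
$$|\partial_\xi^2\mathbf u-\Delta_\alpha\mathbf u+T^2\xi^{-2}\mathbf u|\ll|\nabla\mathbf u|+T|\mathbf u|,\tag{4.2}$$
where $\nabla$ is the gradient in $X$. Differentiating (4.1) shows that $\mathbf U=(\mathbf u,T^{-1}\nabla\mathbf u)$ also satisfies (4.2).

Let $D$ be a derivative of order $k$ as in Lemma 4.1, possibly composed with a fixed element of the enveloping algebra at the real places. By Lemmata 3.2 and 4.1,
$$\int_{[\mathrm{SL}_2]}|D\mathbf u(h,X)|^2\,dh\ll_DT^{2k}\qquad(X\in4I_0).\tag{4.3}$$

## 5. Energy Estimates

**Lemma 5.1.** *Let $\mathbf u$ be a smooth function from $4I_0$ to a Hilbert space that satisfies (4.2). Let $\mu$ be the measure with density $E=T^{-2}|\nabla\mathbf u|^2+\xi^{-2}|\mathbf u|^2$. For every cube $I\subset I_0$ and every cube $Q$,*
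$$\mu(Q\cap2I)\ll\frac{\ell(Q)}{\ell(I)}\,\mu(3I).\tag{5.1}$$
*Moreover, let $\mathcal C(\alpha_0,\delta)$ be the set of $X\in3I_0$ with $\big|\xi-|\alpha-\alpha_0|\big|\le\delta$. Then*
$$\int_{\mathcal C(\alpha_0,\delta)}|\mathbf u|^2\,dX\ll\delta\,\mu(4I_0).\tag{5.2}$$

*Proof.* Put $P=2T^{-2}\operatorname{Re}\langle\nabla_\alpha\mathbf u,\partial_\xi\mathbf u\rangle$, so that $|P|\le T^{-2}|\nabla\mathbf u|^2$. By (4.2),
$$\partial_\xi E-\operatorname{div}_\alpha P=2T^{-2}\operatorname{Re}\langle\partial_\xi\mathbf u,\ \partial_\xi^2\mathbf u-\Delta_\alpha\mathbf u+T^2\xi^{-2}\mathbf u\rangle-2\xi^{-3}|\mathbf u|^2=O(E).$$
Let $0\le\chi\le1$ be a smooth cutoff and $\tau(\alpha)$ a 1-Lipschitz function. Let $\vartheta$ increase linearly from $0$ to $1$ on $[-\delta,\delta]$ and be constant on either side. Integrating the identity against $\chi(X)\vartheta(\xi-\tau(\alpha))$ gives
$$\frac1{2\delta}\int_{|\xi-\tau(\alpha)|\le\delta}\chi\,(E+P\cdot\nabla\tau)\,dX\ll(1+\|\nabla\chi\|_\infty)\,\mu(\operatorname{supp}\chi).$$
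For (5.1), take $\tau$ constant, $\delta=\ell(Q)$, and $\chi$ equal to $1$ on $2I$ and supported in $3I$. For (5.2), take $\tau=|\alpha-\alpha_0|$ and $\chi$ equal to $1$ on $3I_0$ and supported in $4I_0$. Then use $E+P\cdot\nabla\tau\ge\xi^{-2}|\mathbf u|^2$. ∎

We write $\mu_h$ for the measure attached to $\mathbf u(h,\cdot)$, and $\mathcal E(h)$ for the mass of $4I_0$ under the measure attached to $\mathbf U(h,\cdot)$. The density of $\mu_h$ is $\ll|\mathbf U|^2$. Applying (5.2) to $\mathbf U$, we get
$$\mu_h(\mathcal C(\alpha_0,\delta))\ll\delta\,\mathcal E(h),\qquad\mu_h(3I_0)\le\mathcal E(h).\tag{5.3}$$

## 6. Heights of Lattices

For a lattice $\Lambda$ in a Euclidean space, let $\operatorname{ht}_j(\Lambda)$ be the maximum of $\operatorname{covol}(\Lambda\cap V)^{-1}$ over the $j$-dimensional subspaces $V$ spanned by lattice vectors. Put $\operatorname{ht}_0=1$ and $\operatorname{ht}=\max_j\operatorname{ht}_j$. By Minkowski's second theorem, $\operatorname{ht}(\Lambda)$ is comparable to the number of lattice points in the unit ball. Any ball of bounded radius contains $O(\operatorname{ht}(\Lambda))$ lattice points.

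Identify $X=(\alpha,\xi)$ with the real-linear map $m\mapsto\xi m+\overline{\alpha m}$ of $\mathbb C=\mathbb R^2$. These maps are exactly the symmetric matrices, and $X$ has eigenvalues $\xi\pm|\alpha|$. Let
$$\mathbb E=(\mathbb R^2\oplus\mathbb R^2)^p\oplus\mathbb R^{p'},\qquad p\le4 .$$
Let $s(X,\rho)$ act trivially on $\mathbb R^{p'}$, and on each of the other $p$ summands by the symplectic map
$$(m_1,m_2)\mapsto\big(\rho^{1/2}m_1,\ \rho^{-1/2}(m_2+Xm_1)\big).$$
Then $s(X',\rho')s(X,\rho)=s(X+\rho X',\rho\rho')$.

In this section $I$ and $J$ are dyadic subcubes of $I_0$, and $\mu$ is a measure satisfying (5.1). Put
$$s_I=s(X_I,\ell(I)),\qquad\kappa(I)=\big(|I|\,\mu(3I)\big)^{1/2}.$$
For a power of two $L\ge2$, let $\mathcal D_L(I)$ be the set of dyadic subcubes of $I$ of side $\ell(I)/L$.

**Proposition 6.1.** *For every lattice $\Lambda\subset\mathbb E$,*
$$\sum_{J\in\mathcal D_L(I)}\operatorname{ht}(s_J\Lambda)^{1/2}\kappa(J)\ll L^\varepsilon\operatorname{ht}(s_I\Lambda)^{1/2}\kappa(I).$$
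*The constant depends only on $\varepsilon$, $\mathbb E$ and the constant in (5.1).*

The cubes $3J$ lie in $2I$ and have bounded overlap. For $\mathcal J\subset\mathcal D_L(I)$ and $b_J\ge0$, Cauchy–Schwarz therefore gives
$$\sum_{J\in\mathcal J}b_J\kappa(J)\ll\Big(L^{-3}\sum_{J\in\mathcal J}b_J^2\Big)^{1/2}\Big(|I|\,\mu\Big(\bigcup_{J\in\mathcal J}3J\Big)\Big)^{1/2}.\tag{6.1}$$
In particular $\sum_J\kappa(J)\ll\kappa(I)$. We first prove the analogue of the proposition for a single subspace.

**Lemma 6.2.** *For each non-zero decomposable $\mathbf v\in\bigwedge^j\mathbb E$ there is a constant $C(\mathbf v)$ such that, for all $I$ and $L$,*
$$\sum_{J\in\mathcal D_L(I)}\|s_Js_I^{-1}\mathbf v\|^{-1/2}\kappa(J)\le C(\mathbf v)\kappa(I).$$

*Proof.* Constants in this proof may depend on $\mathbf v$. We have $s_Js_I^{-1}=s(X,1/L)$, where $X=(X_J-X_I)/\ell(I)$ runs over a grid of mesh $1/L$ in the unit cube. Abbreviate this map to $s$. The norms below change by bounded factors when $X$ moves by $O(1/L)$, so averages over the grid may be replaced by integrals.

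Let $V$ be the subspace defined by $\mathbf v$. Intersect $V$ with the sum of the first $i$ summands of $\mathbb E$ and project to the $i$-th summand. Let $\mathbf v_i$ be a decomposable vector representing the image. In a basis adapted to this filtration, one sees that a component of $\mathbf v$ is a non-zero multiple of $\mathbf v_1\wedge\dots\wedge\mathbf v_{p+1}$. Here components refer to the orthogonal, $s$-invariant decomposition of $\bigwedge\mathbb E$ by degree in each summand. Since $p\le4$,
$$\|s\mathbf v\|^{-1/2}\ll\prod_{i\le p}\|s\mathbf v_i\|^{-1/2}\le1+\sum_{i\le p}\|s\mathbf v_i\|^{-2}.$$
It thus suffices to show, for non-zero decomposable $\mathbf v\in\bigwedge^j(\mathbb R^2\oplus\mathbb R^2)$, that
$$\sum_J\|s\mathbf v\|^{-2}\kappa(J)\ll\kappa(I).\tag{6.2}$$
This is immediate whenever $\|s\mathbf v\|\gg1$, in particular for $j=0$ and $j=4$. Symplectic duality reduces $j=3$ to $j=1$.

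*The case $j=1$.* Let $\mathbf v=(m_1,m_2)$. If $m_1=0$, then $\|s\mathbf v\|\gg1$. Otherwise $X\mapsto Xm_1$ maps onto $\mathbb R^2$, and
$$\int\|s\mathbf v\|^{-4}dX\ll\int_{\mathbb R^2}(L^{-1}+L|x|^2)^{-2}dx\ll1 .$$
Now (6.2) follows from (6.1).

*The case $j=2$.* If $V=0\oplus\mathbb R^2$, then $\|s\mathbf v\|\asymp L$. If $V$ has a basis $(0,m),(m_1,m_2)$ with $m_1\ne0$, then $\|s\mathbf v\|\ge|m||m_1|$. Otherwise $V$ is the graph of a matrix $-X_0$, and we may normalize $\mathbf v$ so that
$$\|s\mathbf v\|^2=(L^{-1}+La^2)(L^{-1}+Lb^2),$$
where $a\ge b$ are the singular values of $X-X_0$. If $X_0$ is not symmetric, then $\|s\mathbf v\|\ge a\gg1$.

Suppose that $X_0$ is symmetric. For dyadic $r\ge1/L$, let $\mathcal J$ consist of the cubes with $r\le a+1/L<2r$. In eigenvalue coordinates, Lebesgue measure is $\ll a\,da\,db$. Hence
$$L^{-3}\sum_{J\in\mathcal J}\|s\mathbf v\|^{-4}\ll\frac{r^2}{(Lr^2)^2}\int_0^\infty\frac{db}{(L^{-1}+Lb^2)^2}\ll\frac1{Lr^2}.$$
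The cubes $3J$ lie in a cube of side $O(r\ell(I))$, so by (5.1) their union has measure $\ll r\mu(3I)$. By (6.1), they contribute $\ll(Lr)^{-1/2}\kappa(I)$ to (6.2). The sum over $r$ is bounded independently of $L$. ∎

**Lemma 6.3.** *Uniformly for non-zero decomposable $\mathbf v$,*
$$\sum_{J\in\mathcal D_L(I)}\|s_J\mathbf v\|^{-1/2}\kappa(J)\ll_\varepsilon L^\varepsilon\|s_I\mathbf v\|^{-1/2}\kappa(I).$$

*Proof.* For a decomposable unit vector $\mathbf v$, choose a power of two $L(\mathbf v)\ge2$ with $2C(\mathbf v)\le L(\mathbf v)^\varepsilon$. At this fixed scale only finitely many maps $s_Js_I^{-1}$ occur. So the inequality of Lemma 6.2 holds at this scale, with constant $L(\mathbf v)^\varepsilon$, on a neighbourhood of $\mathbf v$.

By compactness and homogeneity there is $L_0=L_0(\varepsilon)$ with the following property. For every $\mathbf v$ and every dyadic cube $I'$, some $L'$ with $2\le L'\le L_0$ satisfies
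$$\sum_{J\in\mathcal D_{L'}(I')}\ell(J)^\varepsilon\|s_J\mathbf v\|^{-1/2}\kappa(J)\le\ell(I')^\varepsilon\|s_{I'}\mathbf v\|^{-1/2}\kappa(I').$$
Starting from $I$, repeatedly subdivide in this way every cube of side at least $L_0\ell(I)/L$. The weighted sum never increases. We end with cubes of side between $\ell(I)/L$ and $L_0\ell(I)/L$, and refining these to $\mathcal D_L(I)$ costs a factor $O_{L_0}(1)$. ∎

*Proof of Proposition 6.1.* We pass from subspaces to lattices as in [EMM, §5]. Let $d=\dim\mathbb E$. Let $R=R(L)\ge1$ bound the norms of $s_Is_J^{-1}$ on all exterior powers, for $J\in\mathcal D_L(I)$. Put
$$H(\Lambda)=\max_jR^{-j(d-j)}\operatorname{ht}_j(\Lambda).$$
For a $\Lambda$-rational subspace $V$, let $d_I(V)$ be the covolume of $s_I(\Lambda\cap V)$. We use the standard inequality [EMM, Lemma 5.6]
$$d_I(V\cap V')\,d_I(V+V')\le d_I(V)\,d_I(V').$$

Choose $V_j$ attaining $\operatorname{ht}_j(s_I\Lambda)$. Suppose that $\operatorname{ht}_j(s_J\Lambda)$ is attained at $V'\ne V_j$, and put $i=j-\dim(V_j\cap V')\ge1$. Then
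$$\operatorname{ht}_j(s_J\Lambda)\le\frac R{d_I(V')}\le\frac R{\sqrt{d_I(V_j)d_I(V')}}\le R\sqrt{\operatorname{ht}_{j-i}(s_I\Lambda)\operatorname{ht}_{j+i}(s_I\Lambda)} .$$
After multiplication by $R^{-j(d-j)}$, the right side is at most $R^{1-i^2}H(s_I\Lambda)$. In all cases, therefore,
$$H(s_J\Lambda)^{1/2}\le H(s_I\Lambda)^{1/2}+\sum_j\big(R^{j(d-j)}d_J(V_j)\big)^{-1/2}.$$
By Lemma 6.3,
$$\sum_{J\in\mathcal D_L(I)}H(s_J\Lambda)^{1/2}\kappa(J)\le C_\varepsilon L^\varepsilon H(s_I\Lambda)^{1/2}\kappa(I),$$
with $C_\varepsilon$ independent of $L$. Fix one $L$ with $C_\varepsilon\le L^\varepsilon$, and iterate. For this $L$ we have $H\asymp_\varepsilon\operatorname{ht}$, and a final incomplete step costs $O_\varepsilon(1)$. This proves the proposition with $2\varepsilon$ in place of $\varepsilon$. ∎

## 7. The Geometric Bound

Fix a fundamental domain $\mathfrak F$ for $[\mathrm{SL}_2]$ inside a Siegel set of elements $h$ with
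$$h_w=n(b)a(Y)k,\qquad b\ll1,\quad Y\gg1,\quad k\in\mathrm{SU}(2),$$
whose other components lie in a fixed compact set. We may assume that $h_v\in\mathrm{SL}_2(\mathcal O_v)$ for finite $v\notin S$. The measure in $Y$ is $dY/Y^3$, so
$$\int_{\mathfrak F}Y^{2-\varepsilon}dh<\infty.\tag{7.1}$$

We have $B_w=\mathbf H\otimes_{\mathbb R}\mathbb C$, where $\mathbf H=\mathbb R\cdot\mathrm{SU}(2)$ is the algebra of Hamilton quaternions. Complex conjugation with respect to this real form is
$$\begin{pmatrix}a&b\\c&d\end{pmatrix}^\sigma=\begin{pmatrix}\bar d&-\bar c\\-\bar b&\bar a\end{pmatrix}.$$
An orthonormal basis of $\mathbf H$ identifies $B_w$ with $\mathbb C^4$. Using the coordinates $(m_1,m_2^\sigma)$ at $w$, we regard $B_\infty^2$ as a space $\mathbb E$ with $p=4$. Then $s(X,\rho)$ acts trivially at the real places, and at $w$ by
$$(m_1,m_2)\mapsto\big(\rho^{1/2}m_1,\ \rho^{-1/2}(m_2+\alpha m_1+\xi m_1^\sigma)\big).$$
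The group $\mathrm{SL}_2(F_\infty)$ acts on the row vectors $(m_1,m_2)$ from the right.

**Lemma 7.1.** *There is a lattice $\mathcal L\subset B$, depending only on $U$, such that $\Lambda_h=(g^{-1}\mathcal Lg)^2h_\infty$ satisfies*
$$\Theta_X(h)\ll T^2\operatorname{ht}\big(s(X,1/T)\Lambda_h\big)^{1/2}$$
*uniformly for $g\in\mathrm{SL}_2(\mathbb C)$, $h\in\mathfrak F$ and $X\in I_0$.*

*Proof.* Let $\iota$ be the canonical involution of $B$. For $m\in B_\infty^2$ put $\tau(m)\Psi(x)=\psi(\operatorname{tr}(xm_2^\iota))\Psi(x+m_1)$. Let $\mathcal L_0\subset B$ be a lattice with dual $\mathcal L_0^*$. Expanding the square and applying Poisson summation gives
$$\Big|\sum_{\gamma\in\gamma_0+\mathcal L_0}\Psi(\gamma)\Big|^2\ll\sum_{m\in\mathcal L_0\times\mathcal L_0^*}|\langle\tau(m)\Psi,\Psi\rangle| .$$
As $h$ runs over $\mathfrak F$, the finite part of $\omega(h)\Phi$ takes finitely many values. Thus $\Theta_X(h)$ is a bounded linear combination of such sums with a fixed $\mathcal L_0$. In them $\Psi(x)=(\omega(h_\infty)\Psi_X)(g^{-1}xg)$, where $\Psi_X=\Phi_X\otimes\bigotimes_{v\text{ real}}\Phi_v$.

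Take any $\mathcal L\supset\mathcal L_0+\mathcal L_0^*$. Conjugation by $g$ preserves the norm form. By the defining property of the Weil representation, $\omega(h_\infty)^{-1}\tau(m)\omega(h_\infty)$ equals $\tau(mh_\infty)$ up to a scalar of modulus one. Hence
$$|\Theta_X(h)|^2\ll\sum_{m\in\Lambda_h}|\langle\tau(m)\Psi_X,\Psi_X\rangle| .$$
The inner product is a Gaussian integral. Its factor at $w$ has modulus
$$\|\Phi_X\|_2^2\exp\big(-\pi T^{-1}\|m_1\|^2-\pi T\|m_2+\alpha m_1+\xi m_1^\sigma\|^2\big),$$
and $\|\Phi_X\|_2^2\asymp T^4$. The factors at real places are fixed Gaussians in $m$. Covering $\mathbb E$ by unit balls finishes the proof. ∎

Let $\rho_T$ be the power of two in $[1/T,2/T)$, and let $\kappa_h$ be the weight attached to $\mu_h$.

**Corollary 7.2.** *For $h\in\mathfrak F$ and any power of two $\rho\in[\rho_T,1/8]$,*
$$\int_{I_0}|\Theta_X(h)|\,|u(h,X)|\,dX\ll T^{2+\varepsilon}\,\Sigma(h,\rho),\qquad\Sigma(h,\rho):=\sum_{\ell(I)=\rho}\operatorname{ht}(s_I\Lambda_h)^{1/2}\kappa_h(I).$$

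*Proof.* On a dyadic cube $J$ of side $\rho_T$ we have $\Theta_X(h)\ll T^2\operatorname{ht}(s_J\Lambda_h)^{1/2}$ and $\int_J|u|\ll\kappa_h(J)$. Apply Proposition 6.1 inside each cube of side $\rho$. ∎

## 8. Proof of the Main Theorems

By Proposition 4.2 and Corollary 7.2, we obtain
$$\sum_{\Pi\in\mathcal P}c_\Pi A_\Pi\ll T^{3/2+\varepsilon}\tag{8.1}$$
as soon as we can choose $\rho=\rho(h)$ with
$$\int_{\mathfrak F}\Sigma(h,\rho(h))\,dh\ll T^\varepsilon.\tag{8.2}$$

### 8.1. The Fourth Moment

Let $z\in\Omega$, so that $g$ is bounded. Choose $\rho\asymp1/Y+1/T$, and note that $Y\rho\gg1$. Write $k=(k_{ij})$ and
$$\delta(X)=\big|\,|k_{22}+\alpha k_{21}|-\xi|k_{21}|\,\big| .$$
We claim that, for $\ell(I)=\rho$,
$$\operatorname{ht}(s_I\Lambda_h)\ll(Y\rho)^4\big(\delta(X_I)+\rho\big)^{-4}.\tag{8.3}$$

To see this, count the $m\in(g^{-1}\mathcal Lg)^2$ with $\|s_I(mh_\infty)\|\le1$. Their components at real places are bounded. At $w$ we have $\|mh_w\|\ll\rho^{-1/2}$, whence $\|m_1\|\ll(Y\rho)^{-1/2}\ll1$. So there are $O(1)$ choices for $m_1$.

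Fix $m_1$. At $w$, the difference $x$ of two admissible values of $m_2$ satisfies
$$\|x\|\ll(Y/\rho)^{1/2},\qquad\big\|(k_{22}+\alpha k_{21})x+\xi\overline{k_{21}}\,x^\sigma\big\|\ll(Y\rho)^{1/2},$$
where $(\alpha,\xi)=X_I$. The real-linear map in the second condition has four singular values $\asymp1$ and four equal to $\delta(X_I)$. So $x$ lies in a box with four sides $\asymp(Y\rho)^{1/2}$ and four sides $\asymp(Y\rho)^{1/2}/(\delta(X_I)+\rho)$. All sides are $\gg1$, so the number of choices is bounded by a constant times the volume. This proves (8.3).

For dyadic $r$ with $\rho\le r\ll1$, consider the cubes with $r\le\delta(X_I)+\rho<2r$. If $r$ is small and such a cube exists, then $|k_{21}|\asymp1$, and all the cubes $3I$ lie in $\mathcal C(-k_{22}/k_{21},O(r))$. So for every $r$, their union has volume $\ll r$ and, by (5.3), $\mu_h$-measure $\ll r\,\mathcal E(h)$. By Cauchy–Schwarz,
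$$\Sigma(h,\rho)\ll\sum_r(Y\rho)^2r^{-1}\mathcal E(h)^{1/2}\ll Y(1+Y/T)\,\mathcal E(h)^{1/2}.$$
A second application of Cauchy–Schwarz, together with (7.1), gives
$$\Big(\int_{\mathfrak F}\Sigma(h,\rho)\,dh\Big)^2\ll T^\varepsilon\int_{\mathfrak F}\big(1+Y^4/T^4\big)\mathcal E(h)\,dh .\tag{8.4}$$

Let $\phi$ be a smooth cusp form of bounded level on $[\mathrm{SL}_2]$. Its Fourier expansion on the Siegel set involves only non-zero $\beta$ in a fixed fractional ideal. For these, $Y^2\ll(Y|\beta_w|)^2\prod_{v\text{ real}}|\beta_v|$. Parseval's identity therefore gives
$$\int_{\mathfrak F}Y^4|\phi|^2dh\ll\sum_D\|D\phi\|_2^2,$$
where $D$ runs over monomials in the Lie algebra of order at most two at $w$ and at most one at each real place. Apply this to the components of $\mathbf u$ and their derivatives in $X$. By (4.3), the integral on the right of (8.4) is $O(1)$. This proves (8.2).

Taking $c_\Pi$ proportional to $A_\Pi$ in (8.1), we find
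$$\sum_{\Pi\in\mathcal P}A_\Pi^2\ll T^{3+\varepsilon}.$$
Suppose that $\Pi$ and $\Pi\otimes\chi$ both contain functions on $M$. Then $\chi$ is unramified at the finite places outside $S$, and $\chi^2$ is trivial on $F_\infty^\times$ and on each $U_v\cap F_v^\times$. There are $O(1)$ such characters. So the representations with $|t-T|\le1$ fall into $O(1)$ admissible sets $\mathcal P$. Since $\sum_{\varphi_j\in\Pi}|\varphi_j(z)|^4\le A_\Pi^2$, Theorem 1.1 follows. ∎

### 8.2. The Sup-Norm

For compact $M$, Theorem 1.2 follows from Theorem 1.1. So let $F$ be imaginary quadratic and $B=M_2(F)$. Let $\varphi\in\Pi$ have norm one, and put $T=t$. We must show that $|\varphi(z)|^2\ll T^{3/2+\varepsilon}$, uniformly in $y_0$.

Let $W_{\mathrm{fin}}$ be a vector of bounded level in the Kirillov model of the finite part of $\Pi$. Suppose that it is normalized and spherical outside $S$, and let $W_S$ be its component in $S$. Then $W_{\mathrm{fin}}(\beta)$ vanishes for $\beta\in F^\times$ outside a fixed fractional ideal. Since $F^\times$ is discrete in $\mathbb A_f^\times$, (3.4) gives
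$$\sum_{\beta\in F^\times}|W_{\mathrm{fin}}(\beta)|^2|\beta|^{-\varepsilon}\ll\int_{\mathbb A_f^\times}|W_{\mathrm{fin}}(y)|^2|y|_{\mathbb A}^{\varepsilon/2}\,d^\times y\ll T^\varepsilon\|W_S\|^2 .\tag{8.5}$$

*Case I: $y_0\ge T^{1/2}$.* The Fourier expansion of $\varphi$ is
$$\varphi(z)=\sum_{\beta\in F^\times}W_{\mathrm{fin}}(\beta)\,|\beta|y_0K_{it}(4\pi|\beta|y_0)\,\psi_w(\beta x_0),$$
where $\|W_S\|^2\ll T^{-1+\varepsilon}e^{\pi t}$ by (3.3) and (3.4). The function $e^{\pi t}K_{it}(x)^2$ is $O(T^{-2/3})$ for all $x>0$, and $O(e^{-x})$ for $x\ge4T$. Cauchy–Schwarz and (8.5) give
$$|\varphi(z)|^2\ll1+T^{-1+\varepsilon}y_0^2\,(T/y_0)^4\,T^{-2/3}\ll T^{4/3+\varepsilon}.$$

*Case II: $y_0\le T^{1/2}$.* We prove (8.2) for $\mathcal P=\{\Pi\}$ and $\rho\asymp y_0^{-2}$.

We may take $\mathcal L=M_2(\mathfrak l)$ for a fractional ideal $\mathfrak l$. The lattice $\mathfrak l^2h_\infty\subset\mathbb C^2$ has $O(Y)$ points in any ball of bounded radius. Pairs of diagonal matrices form a space $\mathbb E$ with $p=2$. Let $\Lambda_h'$ be the image under $h_\infty$ of the pairs of diagonal matrices in $\mathcal L$. Then $\operatorname{ht}(\Lambda_h')\ll Y^2$. We claim that, for $\ell(I)=\rho$,
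$$\operatorname{ht}(s_I\Lambda_h)\ll Y^2\operatorname{ht}(s_I\Lambda'_h).\tag{8.6}$$

We have
$$g^{-1}\begin{pmatrix}a&b\\c&d\end{pmatrix}g=\begin{pmatrix}a-x_0c&\big(b+x_0(a-d)-x_0^2c\big)/y_0\\y_0c&d+x_0c\end{pmatrix}.$$
A point $m\in\Lambda_h$ with $\|s_Im\|\le1$ satisfies
$$\|m\|\ll y_0,\qquad\|m_2+\alpha m_1+\xi m_1^\sigma\|\ll1/y_0 .$$
We count such points in three steps.

1. The pair $(c_1,c_2)$ of lower left entries lies in $y_0\mathfrak l^2h_\infty$ and has size $O(y_0)$. This leaves $O(Y)$ choices.
2. The diagonal part then lies in a translate of $\Lambda_h'$. As $\sigma$ preserves the diagonal, there are $O(\operatorname{ht}(s_I\Lambda'_h))$ choices for it.
3. The pair $(b_1,b_2)$ of upper right entries then lies in a translate of $y_0^{-1}\mathfrak l^2h_\infty$. The conditions $c_2+\alpha c_1-\xi\bar b_1\ll1/y_0$ and $b_2+\alpha b_1-\xi\bar c_1\ll1/y_0$ determine it up to $O(1/y_0)$. This leaves $O(Y)$ choices.

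This proves (8.6). Applying Proposition 6.1 to $\Lambda'_h$ and $I_0$, we obtain
$$\Sigma(h,\rho)\ll T^\varepsilon Y^2\mu_h(3I_0)^{1/2}.$$
By (7.1) and Cauchy–Schwarz, it remains to show that
$$\int_{\mathfrak F}Y^{2+\varepsilon}\mu_h(3I_0)\,dh\ll T^{O(\varepsilon)}.\tag{8.7}$$

Let $W_p$ be the Kirillov function of a smooth vector $p$, so that $\|W_p\|=\|W_w\|\,\|p\|$. Parseval's identity on the Siegel set and (8.5) give
$$\int_{\mathfrak F}Y^{2+\varepsilon}|f[p](h)|^2dh\ll T^\varepsilon\int_{\mathrm{SU}(2)}\int_{\mathbb C^\times}|W_{kp}(y)|^2|y|^\varepsilon\,d^\times y\,dk .$$
In the Kirillov model, multiplication by $i\operatorname{Re}y$ and by $i\operatorname{Im}y$ is given by elements of the Lie algebra. By Hölder's inequality, the right side is
$$\ll T^\varepsilon\|W_w\|^2\,\|p\|^{2-\varepsilon}\Big(\sum_D\|Dp\|\Big)^\varepsilon,$$
where $D$ runs over a basis of the Lie algebra. Apply this to $p_X$ and to the components of $T^{-1}\nabla p_X$. Lemma 4.1 and the bound $\|W_w\|^2\ll T^\varepsilon N^2$ of Lemma 3.2 then give (8.7).

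Thus (8.2) holds, and (8.1) yields $|\varphi(z)|^2\ll T^{3/2+\varepsilon}$. This completes the proof of Theorem 1.2. ∎

## References

[As] E. Assing, *On sup-norm bounds part I: ramified Maaß newforms over number fields*, arXiv:1710.00362.

[AH] E. Assing and P. Humphries, *Spectral fourth moments of Hecke–Maaß cusp forms*, arXiv:2607.13518.

[BR] J. Bernstein and A. Reznikov, *Analytic continuation of representations and estimates of automorphic forms*, Ann. of Math. 150 (1999).

[BHM] V. Blomer, G. Harcos and D. Milićević, *Bounds for eigenforms on arithmetic hyperbolic 3-manifolds*, Duke Math. J. 165 (2016).

[BHMM] V. Blomer, G. Harcos, P. Maga and D. Milićević, *The sup-norm problem for GL(2) over number fields*, J. Eur. Math. Soc. 22 (2020).

[BGHM] P. Buterus, F. Götze, T. Hille and G. Margulis, *Distribution of values of quadratic forms at integral points*, Invent. Math. 227 (2022).

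[EMM] A. Eskin, G. Margulis and S. Mozes, *Upper bounds and asymptotics in a quantitative version of the Oppenheim conjecture*, Ann. of Math. 147 (1998).

[HK] M. Harris and S. Kudla, *On a conjecture of Jacquet*, arXiv:math/0111238.

[HL] J. Hoffstein and P. Lockhart, *Coefficients of Maass forms and the Siegel zero*, Ann. of Math. 140 (1994).

[IS] H. Iwaniec and P. Sarnak, *$L^\infty$ norms of eigenfunctions of arithmetic surfaces*, Ann. of Math. 141 (1995).

[JL] H. Jacquet and R. P. Langlands, *Automorphic forms on GL(2)*, Lecture Notes in Math. 114, Springer, 1970.

[KNS] I. Khayutin, P. D. Nelson and R. S. Steiner, *Theta functions, fourth moments of eigenforms, and the sup-norm problem II*, arXiv:2207.12351.

[KS] I. Khayutin and R. S. Steiner, *Theta functions, fourth moments of eigenforms, and the sup-norm problem I*, arXiv:2009.07194.

[Li] X. Li, *Upper bounds on L-functions at the edge of the critical strip*, Int. Math. Res. Not. (2010).

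[MV] P. Michel and A. Venkatesh, *The subconvexity problem for $\mathrm{GL}_2$*, Publ. Math. IHÉS 111 (2010).

[Mi] D. Milićević, *Large values of eigenfunctions on arithmetic hyperbolic 3-manifolds*, Geom. Funct. Anal. 21 (2011).

[Ne] P. D. Nelson, *Evaluating modular forms on Shimura curves*, Math. Comp. 84 (2015).

[RS] Z. Rudnick and P. Sarnak, *The behaviour of eigenstates of arithmetic hyperbolic manifolds*, Comm. Math. Phys. 161 (1994).

[Sa] P. Sarnak, *Integrals of products of eigenfunctions*, Int. Math. Res. Not. (1994).

[Sh] H. Shimizu, *Theta series and automorphic forms on $\mathrm{GL}_2$*, J. Math. Soc. Japan 24 (1972).

[St1] R. S. Steiner, *Sup-norm of Hecke–Laplace eigenforms on $S^3$*, Math. Ann. 377 (2020).

[St2] R. S. Steiner, *Theta functions, fourth moments of eigenforms, and the sup-norm problem III*, arXiv:2311.16255.

[Wa] J.-L. Waldspurger, *Sur les valeurs de certaines fonctions L automorphes en leur centre de symétrie*, Compositio Math. 54 (1985).
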